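\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\polylog}{polylog}

\title{Subgroup Ladders and Graph Isomorphism\\ in the Context of Tree Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that graphs with $n$ vertices and tree width $k$ can be canonized, and hence tested for isomorphism, in time $2^{\polylog k}n^{O(1)}$. The best previous isomorphism tests take time $2^{k\polylog k}n^{O(1)}$ and $n^{\polylog k}$. The algorithm has two parts. We compute in polynomial time an isomorphism invariant family of tree decompositions of width polynomial in $k$. We then merge the results for the children of a bag using a new canonization algorithm for sets of labeling cosets, which combines ladders of subgroups with lower bounds on the size of designs.

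The second part also shows that hypergraph isomorphism can be decided in time quasipolynomial in the number of vertices and polynomial in the number of edges. This answers a question of Babai.
\end{abstract}

\section{Introduction}

Two graphs are isomorphic if one can be turned into the other by renaming vertices. Babai showed that this can be decided in quasipolynomial time~\cite{B16}, and later that a canonical representative of an isomorphism class can be computed within such a bound~\cite{B19}. No polynomial-time algorithm is known.

This paper concerns running times of the form $f(k)n^{O(1)}$, where $k$ is the tree width. Since $k<n$, such a bound gives time $f(n)n^{O(1)}$ for all graphs. The natural goal is therefore a quasipolynomial function $f$. A polynomial one would place graph isomorphism in~P.

\emph{Related work.} Bodlaender gave an $n^{O(k)}$ isomorphism test~\cite{Bod90}. Otachi and Schweitzer~\cite{OS} proved that isomorphism is fixed-parameter tractable whenever an invariant family of potential bags capturing a tree decomposition can be computed in fpt time. They applied this to restricted forms of strong tree width and left tree width open. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{LPPS} settled that case with running time $2^{O(k^5\log k)}n^5$. Grohe, Neuen, Schweitzer and Wiebking~\cite{GNSW} obtained $2^{k\polylog k}n^{O(1)}$ for isomorphism and $2^{O(k^2\log k)}n^{O(1)}$ for canonization. Wiebking~\cite{W} gave an isomorphism test with the incomparable bound $n^{\polylog k}$. A recent preprint~\cite{HJ} gives $n^{O(\log d)}$ for maximum degree $d$, and thus $n^{O(\log n)}$ in general.

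One obstacle to a subexponential $f$ is that the incidence graph of a hypergraph with $n$ vertices has tree width at most $n$. For hypergraphs with $m$ edges the known bounds are $2^{O(n)}$, due to Luks~\cite{L99}, and $(n+m)^{\polylog n}$, due to Neuen~\cite{N} and Wiebking~\cite{W}. Babai asked whether $2^{\polylog n}m^{O(1)}$ is possible~\cite{B18}. Such a bound was known for explicitly listed relations, that is, sets of ordered tuples~\cite{W}. Dynamic programming over a decomposition leads to the more general problem of canonizing a set of $m$ labeling cosets on $n$ points. It can be solved in time $2^{O(n)}m^{O(1)}$~\cite{SW} and in time $(n+m)^{\polylog n}$~\cite{W}.

\emph{Our results.} We give a deterministic algorithm that canonizes graphs of tree width $k$ in time
\[2^{\polylog k}\,n^{O(1)}\]
(Theorem~\ref{thm:main}). It needs neither a decomposition nor a family of bags as input. The bound implies both $2^{k\polylog k}n^{O(1)}$ and $n^{\polylog k}$, and it applies to all the width parameters considered in~\cite{OS}.

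The main step is to canonize $m$ labeling cosets on $n$ points in time $2^{\polylog n}m^{O(1)}$ (Theorem~\ref{thm:cosets}). This answers Babai's question. To see the idea, take a uniform hypergraph that is neither empty nor complete, and let $j$ be least such that the $j$-sets do not all lie in the same number of edges. The hypergraph is then a $(j-1)$-design, and the Ray-Chaudhuri--Wilson inequality~\cite{RW} forces $\binom nj\le n^{O(1)}m^2$. We can thus afford to canonize the resulting coloring of $j$-sets completely. This replaces $\Sym(n)$ by a proper subgroup without any branching. We show that the same can be done for every permutation group and every action of it. The costs of successive steps then add up instead of multiplying.

We also show that the parts left after splitting along clique separators have invariant tree decompositions of width $O(k^6)$, computable in polynomial time once a root bag is fixed (Theorem~\ref{thm:decomp}). The corresponding width in~\cite{GNSW} is $2^{O(k\log k)}$.

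Several ideas come from earlier work. Sequences of subgroups that go both down and up were used by Schmalz~\cite{Sch} to enumerate double cosets. The rank argument for designs goes back to Rao~\cite{Rao} and to~\cite{RW}. Processing orbits and blocks is Luks's method~\cite{L82}, and the bottom-up merging of labeling cosets follows~\cite{SW,W}. Our decomposition follows the scheme of~\cite{LPPS}, but replaces its exhaustive search for separators by a fractional separator in the style of~\cite{LR}. Through the cited group theory, our results depend on the classification of finite simple groups.

\section{Preliminaries}

Graphs are finite and simple, logarithms are binary, and $[n]=\{1,\dots,n\}$. An \emph{adhesion set} of a tree decomposition is the intersection of two adjacent bags. A construction is \emph{invariant} if it commutes with isomorphisms of its input. A \emph{canonical form} assigns to each graph an isomorphic graph, the same one for isomorphic inputs.

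\begin{theorem}[\cite{Lei,ES}, as stated in~\cite{GNSW}]\label{thm:atoms}
For a connected graph one can compute in polynomial time an invariant rooted tree decomposition with $O(n)$ nodes whose adhesion sets are cliques and whose bags induce connected graphs without clique separators.
\end{theorem}

Groups act on the right, and maps are composed from left to right. We write $\Gamma_A$ and $\Gamma_{(A)}$ for the setwise and the pointwise stabilizer of $A$. A group acts on $B$ as a \emph{giant} if it induces $\Alt(B)$ or $\Sym(B)$. Groups are given by generators. Orders, orbits, blocks, kernels and pointwise stabilizers can be computed in polynomial time~\cite{Ser}. Setwise stabilizers and intersections can be computed in quasipolynomial time~\cite{B16}.

\begin{theorem}[Babai~\cite{B16}]\label{thm:babai}
Let $\Gamma\le\Sym(W)$ act as a giant on a set $S$ with $|S|>\max\{8,2+\log|W|\}$. Call $v\in W$ \emph{affected} if $\Gamma_v$ does not act on $S$ as a giant. Then the pointwise stabilizer of all unaffected points acts on $S$ as a giant. Moreover, the orbits of $\Gamma_{(S)}$ on affected points have length at most $|W|/|S|$.
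\end{theorem}

\begin{theorem}[Cameron~\cite{Cam}, Mar\'oti~\cite{Mar}]\label{thm:cameron}
A primitive group of degree $x\ge25$ and order at least $x^{1+\log x}$ lies between $\Alt(B)^r$ and $\Sym(B)\wr\Sym(r)$ in their product action on $\binom Bs^r$, where $|B|\ge5$ and $1\le s<|B|/2$. This structure can be computed in polynomial time~\cite{BLS}.
\end{theorem}

A \emph{labeling} of an $n$-set $V$ is a bijection $\rho\colon V\to[n]$. A \emph{labeling coset} is a set $\Lambda=\rho\Gamma$ with $\Gamma\le\Sym(n)$. A bijection $\phi\colon V\to V'$ maps $\Lambda$ to $\phi^{-1}\Lambda$, so $\Aut(\Lambda)=\rho\Gamma\rho^{-1}$. A \emph{canonical labeling} of an object $J$ on $V$ is an invariantly assigned labeling coset of the form $\Aut(J)\rho$. The image of $J$ under any of its members is the canonical form of $J$.

For subgroups and cosets in $\Sym(n)$ we always use the lexicographically least coset representatives along the stabilizer chain of $1,\dots,n$. These are computable in polynomial time. Such objects can therefore be sorted, and the output of a deterministic algorithm on them does not depend on the generators supplied.

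\begin{theorem}[Wiebking~\cite{W}, using~\cite{B19}]\label{thm:small}
Canonical labelings of an ordered pair of labeling cosets on $n$ points can be computed in time $2^{\polylog n}$. For a set of $t$ labeling cosets they can be computed in time $2^{\polylog(n+t)}$.
\end{theorem}

Any algorithm for sets extends to sets $J$ of colored cosets, where colors are strings. We canonize each color class and merge the results in the order of the colors, using the algorithm for pairs. We can also canonize \emph{within} a labeling coset $\Lambda$, that is, find a canonical labeling of $(\Lambda,J)$ contained in $\Lambda$. Indeed, let $\Theta$ be any canonical labeling of $(\Lambda,J)$. The coset $\tau^{-1}\Lambda$ is the same for all $\tau\in\Theta$. If $\pi$ is its least element, then $\Theta\pi$ is as required.

\section{Ladders of subgroups}\label{sec:ladders}

Let $\Delta\le\Gamma\le\Sym(n)$ and let $\mu$ be a probability measure on $\Gamma$. We write $\|\mu\|_\Delta$ for the number of cosets $\Delta\gamma$ of positive measure. We call $\mu$ \emph{balanced} for $K\le\Gamma$ if $\mu(\gamma K\gamma')=1/[\Gamma:K]$ for all $\gamma,\gamma'\in\Gamma$. Fix $\alpha=130$. For $c\ge 1$, a \emph{$c$-ladder from $\Gamma$ to $\Delta$} is a sequence $\Gamma=K_0,K_1,\dots,K_\ell=\Delta$ of subgroups of $\Gamma$ with the following properties.
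\begin{enumerate}
\item[(L1)] $[K_{i-1}:K_{i-1}\cap K_i]\le c$ for all $i\ge1$.
\item[(L2)] If $\mu$ is balanced for $K_0,\dots,K_i$, then $[\Gamma:K_i]\le c\,\|\mu\|_\Delta^\alpha$.
\end{enumerate}
Thus a measure supported on few cosets becomes unbalanced before the index gets large. The uniform measure is balanced for all subgroups, so (L2) implies $[\Gamma:K_i]\le c\,[\Gamma:\Delta]^\alpha$. We will show that ladders with quasipolynomial $c$ always exist. We begin with rules for combining them.

\begin{lemma}\label{lem:compose}
Let $K,\Delta\le\Gamma$, $D=[\Gamma:K]$ and $d=[\Delta:\Delta\cap K]$. Let $L_0,\dots,L_r$ be a $c$-ladder from $K$ to a group $R\ge\Delta\cap K$.
\begin{enumerate}
\item If a measure $\mu$ on $\Gamma$ is balanced for $L_0,\dots,L_i$, then $[\Gamma:L_i]\le cD\,(d\,\|\mu\|_\Delta/D)^\alpha$.
\item If $R=\Delta\cap K$, then $\Gamma,L_0,\dots,L_r,\Delta$ is a $cD$-ladder.
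\item If $R=\Delta\cap K$ and $d^2\le D$, then any $c_0$-ladder from $\Gamma$ to $K$, followed by $L_1,\dots,L_r,\Delta$, is a $\max\{c_0d^\alpha,c\}$-ladder.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\|\mu\|_{\Delta\cap K}\le d\|\mu\|_\Delta$. Hence some coset $K\gamma$ contains at most $d\|\mu\|_\Delta/D$ cosets of $\Delta\cap K$ of positive measure. Define $\mu'(x)=D\mu(x\gamma)$ for $x\in K$. This is a probability measure on $K$, balanced for $L_0,\dots,L_i$, with $\|\mu'\|_R\le d\|\mu\|_\Delta/D$. Applying (L2) to $\mu'$ gives Part~1.

In Parts~2 and~3, (L1) is immediate. The last member satisfies (L2), because a measure balanced for $\Delta$ has $\|\mu\|_\Delta=[\Gamma:\Delta]$. Part~2 now follows from Part~1 and $d\le D$. For Part~3, use $\|\mu\|_K\le d\|\mu\|_\Delta$ on the first ladder and $D(d/D)^\alpha\le1$ on the second.
\end{proof}

Part~3 with $d=1$ says that $c$-ladders along a descending chain of groups concatenate to a $c$-ladder. Nontrivial ladders come from the following rank argument.

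\begin{lemma}\label{lem:rank}
Let $\nu$ be a probability measure on a finite set $\Omega$ with support of size $m$. Let $f_1,\dots,f_r$ be linearly independent real functions on $\Omega$. If every product $f_if_j$ has the same expectation under $\nu$ as under the uniform measure, then $m\ge r$.
\end{lemma}
\begin{proof}
The matrix of these expectations is positive definite for the uniform measure. For $\nu$ it is a sum of $m$ matrices of rank at most one.
\end{proof}

\begin{lemma}\label{lem:subsets}
Let $\Gamma$ act as a giant on a set $B$ of size $b\ge5$, and let $A=\{x_1,\dots,x_a\}\subseteq B$ with $a\le b/2$. The groups $K_j=\Gamma_{\{x_1,\dots,x_j\}}$ for $0\le j\le a$ form a $b$-ladder from $\Gamma$ to $\Gamma_A$.
\end{lemma}
\begin{proof}
(L1) is clear. Let $\mu$ be balanced for $K_j$. Let $\nu$ be the distribution of $A^\gamma$ on $\binom Ba$ for $\gamma\sim\mu$. Its support has size $m=\|\mu\|_{\Gamma_A}$. For $j$-sets $T'$ and $T$, the event $T'^\gamma=T$ is a two-sided translate of $K_j$. Summing over $T'\subseteq A$ shows that $T\subseteq A^\gamma$ has the same probability as under the uniform measure. By double counting, the same holds for smaller sets $T$.

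Let $u=\lfloor j/2\rfloor$. The indicators of containing a given $u$-set are linearly independent on $\binom Ba$, since $u\le a\le b-u$~\cite{Got}. Lemma~\ref{lem:rank} gives $m\ge\binom bu$. Hence $[\Gamma:K_j]=\binom bj\le b\binom bu^2\le bm^2$.
\end{proof}

From now on $N\ge n$ bounds the size of the explicitly listed sets on which our groups act, and $\lambda=\lceil\log N\rceil$. By increasing $N$ we may assume that $\lambda$ exceeds any fixed constant. A \emph{Johnson structure} for an action of $\Gamma$ on $W$ consists of a giant action on a set $B$ and an equivariant map $\sigma\colon W\to\binom Bs$ with $1\le s\le\lambda$. All fibers of $\sigma$ have the same size. The next lemma is the usual reduction to this situation, as in~\cite{B16}.

\begin{lemma}\label{lem:johnson}
Let $\Gamma$ be transitive on $W$, with $2\le|W|\le N$. In polynomial time one can find a subgroup $\Gamma_1$ of index $2^{O(\lambda^2)}$ such that one of the following holds.
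\begin{enumerate}
\item[(a)] All orbits of $\Gamma_1$ on $W$ have length at most $|W|/2$.
\item[(b)] $\Gamma_1$ has a Johnson structure with $4\lambda\le|B|\le|W|$ and fibers of size at most $|W|/2$. It induces $\Alt(B)$ on $B$, and this action factors through its action on $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a system of at least two blocks on which $\Gamma$ acts primitively. Suppose the induced group is as in Theorem~\ref{thm:cameron} with $|B|\ge4\lambda$. Then $r,s\le\lambda$. Let $\Gamma_1$ be the preimage of $\Alt(B)^r$, which has index at most $2^rr!$. Let $\sigma(v)$ be the first coordinate of the block of $v$. This gives~(b).

If the induced group is as in that theorem with $|B|<4\lambda$, its order is at most $|B|^{|B|r}r!\le N^{4\lambda}\lambda!$. In all remaining cases its order is also $2^{O(\lambda^2)}$, by the theorem. The kernel then satisfies~(a).
\end{proof}

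We want a ladder to the stabilizer $\Delta$ of a subset of $W$. In the presence of a Johnson structure there are two cases, depending on whether $\Delta$ is a giant on $B$. The next two lemmas deal with them.

\begin{lemma}\label{lem:short}
Let $\Delta$ act on a sufficiently large set $B$ of size $b$, but not as a giant. In polynomial time one can find $A\subseteq B$ with $1\le|A|\le b/2$ such that $d=[\Delta:\Delta_A]$ satisfies $d\le b^{1+\log b}$ and $d^2\le\binom b{|A|}$.
\end{lemma}
\begin{proof}
If $\Delta$ is intransitive, take a smallest orbit, so that $d=1$. If it is imprimitive, take a nontrivial block, so that $d^2\le b^2/4\le\binom b2$. If it induces a primitive group of order less than $b^{1+\log b}$, take any set of size $\lfloor b/2\rfloor$.

Otherwise Theorem~\ref{thm:cameron} applies with $(r,s)\ne(1,1)$. Fix an $r$-tuple of $s$-sets, and consider the tuples obtained from it by exchanging one element in one coordinate. They form a set of size between $3$ and $b-3$ that is invariant under the stabilizer of the fixed tuple. Take this set or its complement. Then $d^2\le b^2\le\binom b3$.
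\end{proof}

Now suppose that $\Gamma$ has a Johnson structure with $B=[b]$ and $b\ge4\lambda$. Let $E\subseteq W$, and suppose that $\Delta=\Gamma_E$ is a giant on $B$. Let $\Omega$ be the $\Gamma$-orbit of $E$. For $T\subseteq B$ put
\[W_T=\{v\in W\mid\sigma(v)\cap T\ne\emptyset\},\]
and call $E'\cap W_T$ the \emph{trace} of $E'\in\Omega$ on $T$. Knowing it amounts to knowing the traces on the single elements of $T$.

For each $j$, the group $\Delta$ is transitive on the pairs $(T,i)$ with $|T|=j-1$ and $i\in B\setminus T$. Hence $\Gamma$ is transitive on the triples $(E',T,i)$. So the members of $\Omega$ that agree with $E'$ on $T$ have a number $\ell_j$ of different traces on $i$ that depends only on $j$. Clearly $\ell_1\ge\ell_2\ge\dots\ge\ell_b$. On a $j$-set there are $h_j=\ell_1\cdots\ell_j$ traces, all equally frequent in $\Omega$, and $h_b=|\Omega|$. Let $P_j$ be the stabilizer in $\Gamma$ of the pair $([j],E\cap W_{[j]})$. It has index $\binom bjh_j$ and is transitive on the members of $\Omega$ that agree with $E$ on $[j]$.

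\begin{lemma}\label{lem:design}
In this setting, let $\mu$ be balanced for $P_j$ and let $m=\|\mu\|_\Delta$. Then $h_j\le m$. If $\ell_j\ge2$, then also $\binom bj\le b^{15}m^{64}$.
\end{lemma}
\begin{proof}
Let $\nu$ be the distribution of $E^\gamma$ for $\gamma\sim\mu$, and let $|T|=j$. The event that $E^\gamma$ has a prescribed trace on $T$ is a disjoint union of two-sided translates of $P_j$, one for each possible preimage of $T$. So this trace is distributed as under the uniform measure. In particular $h_j\le m$.

Let $\ell_j\ge2$ and $u=\lfloor j/16\rfloor$. We may assume $u\ge1$. It suffices to prove
\begin{equation}\label{eq:rao}
m\ge\Big(\frac b{5u}\Big)^u.
\end{equation}
Indeed, $b/u\ge16$ then gives $\binom bu\le(eb/u)^u\le m^4$, and $\binom bj\le b^{15}\binom bu^{16}$. If $\ell_{u+1}\ge b/5$, then $m\ge h_u\ge(b/5)^u$ and we are done. So assume that $\ell:=\ell_{u+1}<b/5$.

Let $B'=B\setminus[u]$, and let $\Omega'$ consist of the members of $\Omega$ that agree with $E$ on $[u]$. For $i\in B'$ let
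\[Z_i=\{(i,E'\cap W_{\{i\}})\mid E'\in\Omega'\}.\]
Each $Z_i$ has $\ell$ elements, and $P_u$ acts on their union. Say that an element of $P_u$ \emph{lives on} $I\subseteq B'$ if it fixes $Z_i$ pointwise for all $i\in B'\setminus I$. The group $\Delta'=\Delta_{[u]}$ is contained in $P_u$ and is a giant on $B'$.

We first find an element of $\Delta'$ that lives on three points. Choose a prime $p$ with $\ell<p\le2\ell$. It is odd, and $2p-1\le|B'|$. Every $p$-cycle on $B'$ lifts to an element of $\Delta'$ whose order is a power of $p$. This lift lives on the support of the cycle, because $p>\ell$. Take two $p$-cycles whose supports share exactly one point $i_0$, with lifts $\delta_1$ and $\delta_2$. The commutator of two permutations moves only points of the intersection of their supports and the images of these points under the two permutations. Hence $\delta=\delta_1^{-1}\delta_2^{-1}\delta_1\delta_2$ lives on $I=\{i_0,i_0^{\delta_1},i_0^{\delta_2}\}$. It induces a $3$-cycle on $I$.

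Let $i\in I$. Since $\ell_{u+2}\ge\ell_j\ge2$, some $E'\in\Omega'$ agrees with $E$ on $i$ but not on $i^\delta$. As $\delta$ fixes $E$, the set $E'^\delta$ does agree with $E$ on $i^\delta$. So $\delta$ moves $E'$. Conjugating $\delta$ by an element of $P_u$ that maps $E'$ to $E$, we obtain an element that lives on three points and moves $E$.

Conjugating further by elements of $\Delta'$, we obtain $\tau_1,\dots,\tau_r\in P_u$ that all move $E$ and live on pairwise disjoint triples $I_1,\dots,I_r$, where $r=\lfloor|B'|/3\rfloor\ge b/5$. Choose $i_a\in I_a$ on which $E^{\tau_a}$ and $E$ differ. For a $u$-subset $J$ of $[r]$ define a function $f_J$ on $\Omega$ as follows. We set $f_J(E')=1$ if $E'\in\Omega'$ and $E'$ differs from $E$ on $i_a$ for every $a\in J$, and $f_J(E')=0$ otherwise.

Let $E_J$ be the image of $E$ under the product of the $\tau_a$ with $a\in J$. It agrees with $E^{\tau_a}$ on $I_a$ for $a\in J$, and with $E$ on all other elements of $B$. Thus $f_J(E_{J'})=1$ if and only if $J=J'$, and the $f_J$ are linearly independent. Each product $f_Jf_{J'}$ depends only on the trace on a set of size at most $3u\le j$. Lemma~\ref{lem:rank} gives $m\ge\binom ru\ge(r/u)^u$, which proves~\eqref{eq:rao}.
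\end{proof}

\begin{lemma}\label{lem:setstab}
Let $\Gamma$ act on $W$ with $|W|\le N$, and let $E\subseteq W$. A $2^{O(\lambda^4)}$-ladder from $\Gamma$ to $\Gamma_E$ can be computed in time $2^{\polylog N}$.
\end{lemma}
\begin{proof}
Say that an instance $(\Gamma,W,E)$ has \emph{size} at most $w$ if all orbits on $W$ have length at most $w$. Instances of size less than $2$ are trivial. Put $\theta=1-1/(3\lambda)$, and assume that we can construct $c'$-ladders for size $\theta w$. We construct $2^{O(\lambda^2)}c'$-ladders for size $w$. After $O(\lambda^2)$ such steps we reach size $N$.

Choose an orbit $W'$, pass to the stabilizer of $E\cap W'$, and repeat with the new group on $W\setminus W'$. Since ladders concatenate, it suffices to treat transitive instances with $|W|\le w$. Apply Lemma~\ref{lem:johnson}, and pass to $\Gamma_1$ by Lemma~\ref{lem:compose}(2). In outcome~(a) we are done.

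It remains to treat instances with $|W|\le w$ and a Johnson structure with $b=|B|\le N$ and fibers of size at most $w/2$. For these we construct $\beta c'$-ladders by induction on $b$. Here $\beta=2^{O(\lambda^2)}$ is fixed and sufficiently large. Let $\Delta=\Gamma_E$.

\emph{Case 1: $b<4\lambda$.} The kernel of the action on $B$ has index at most $(4\lambda)!$, and its orbits lie within fibers. Apply Lemma~\ref{lem:compose}(2).

\emph{Case 2: $b\ge4\lambda$ and $\Delta$ is not a giant on $B$.} Take $A$ and $d$ from Lemma~\ref{lem:short}, and put $a=|A|$ and $K=\Gamma_A$. Let $W'=\{v\mid\sigma(v)\subseteq B\setminus A\}$. The action of $K$ on $W'$ has a Johnson structure on $B\setminus A$. By induction there is a $\beta c'$-ladder from $K$ to $K_{E\cap W'}$.

We claim that the orbits of $K$ on $W\setminus W'$ have length at most $\theta w$. On such an orbit, $|\sigma(v)\cap A|$ has a constant value $j\ge1$. Let $n_j$ count the $s$-sets that meet $A$ in $j$ points. Since $a\le b/2$ and $s\le b/4$,
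\[\frac{n_{j-1}}{n_j}=\frac{j\,(b-a-s+j)}{(a-j+1)(s-j+1)}\ge\frac1{2s}.\]
Therefore $n_j/\binom bs\le2s/(2s+1)\le\theta$, and the claim follows.

So a $c'$-ladder leads on from $K_{E\cap W'}$ to $K_E=\Delta\cap K$. Lemma~\ref{lem:subsets} gives a $b$-ladder from $\Gamma$ to $K$, and $d^2\le[\Gamma:K]$. By Lemma~\ref{lem:compose}(3) we obtain a ladder with parameter $\max\{bd^\alpha,\beta c'\}=\beta c'$.

\emph{Case 3: $b\ge4\lambda$ and $\Delta$ is a giant on $B$.} We use the notation introduced before Lemma~\ref{lem:design}. Let $t$ be least with $h_t=|\Omega|$. Then $P_t\le\Delta$, and $\ell_j\ge2$ for $j\le t$. For $1\le j\le t$, let $Q_j$ be the stabilizer of the point $j$ in $P_{j-1}$, and let $R_j$ be the stabilizer of $E\cap W_{\{j\}}$ in $Q_j$. Then
\[[P_{j-1}:Q_j]\le b,\qquad [Q_j:R_j]\le\ell_j,\qquad \Delta\cap Q_j\le R_j\le P_j.\]
As $|W_{\{j\}}|=s|W|/b\le w/4$, we can construct a $c'$-ladder $\mathcal L_j$ from $Q_j$ to $R_j$. We output
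\[P_0,\ \mathcal L_1,\ P_1,\ \mathcal L_2,\ \dots,\ \mathcal L_t,\ P_t,\ \Delta.\]
(L1) is clear. Each of $P_1,\dots,P_t,\Delta$ contains its predecessor, so it suffices to check (L2) for a member $L$ of some $\mathcal L_j$. Let $\mu$ be balanced for all members up to $L$, and let $m=\|\mu\|_\Delta$.

If $j\le2$, then $[\Delta:\Delta\cap Q_j]\le b^2$, and Lemma~\ref{lem:compose}(1) gives $[\Gamma:L]\le c'b^{2\alpha}m^\alpha$. If $j\ge3$, apply Lemma~\ref{lem:design} to $P_{j-1}$. It gives $\ell_j^2\le h_{j-1}\le m$ and $\binom b{j-1}\le b^{15}m^{64}$. Hence
\[[\Gamma:L]=[\Gamma:Q_j]\,[Q_j:L]\le b\binom b{j-1}h_{j-1}\cdot c'\ell_j^\alpha\le c'b^{16}m^{65+\alpha/2}=c'b^{16}m^\alpha.\]

\emph{Running time.} An instance of size $w$ makes $O(N^2)$ calls on instances of size $\theta w$. Apart from these calls it performs polynomially many of the group operations from the preliminaries. The recursion has depth $O(\lambda^2)$. This bounds both the time and the length of the ladder.
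\end{proof}

To reach arbitrary subgroups, we show that every proper subgroup lies in a proper subgroup that is a set stabilizer in an action of quasipolynomial degree.

\begin{lemma}\label{lem:detect}
Given $\Delta<\Gamma\le\Sym(n)$, one can find in time $2^{\polylog n}$ a subgroup $K\le\Gamma$ of index $2^{O(\log^3n)}$ with $\Delta K\ne\Gamma$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of cosets $\Delta\gamma$. We seek a subgroup that is intransitive on $\Omega$, and call any such subgroup a \emph{solution}. Transitivity can be tested by computing the order of an intersection with $\Delta$. Here $\lambda=O(\log n)$.

We maintain a $\Gamma$-invariant set $W\subseteq[n]$ and a normal subgroup $M$ of $\Gamma$ that is transitive on $\Omega$ and satisfies $M_{(W)}\le\Delta$. Being normal, $M_{(W)}$ then acts trivially on $\Omega$. Initially $W=[n]$ and $M=\Gamma$. Since $|\Omega|>1$, the group $M$ always acts nontrivially on $W$. We use two reductions.

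\emph{Splitting.} Let $W$ be the disjoint union of invariant sets $W_1$ and $W_2$. If $M_{(W_1)}$ is transitive on $\Omega$, replace $(M,W)$ by $(M_{(W_1)},W_2)$. Otherwise replace $(\Delta,W)$ by $(\Delta M_{(W_1)},W_1)$. A solution of the new instance solves the old one. By repeated splitting we can make $W$ a single orbit.

\emph{Descending.} Let $\Gamma_1\le\Gamma$ have index $D$, and put $M_1=M\cap\Gamma_1$. If $M_1$ is transitive on $\Omega$, continue with $(\Gamma_1,\Delta\cap\Gamma_1,M_1,W)$. This multiplies the index of the eventual solution by $D$. Otherwise $M_1$ has between $2$ and $D$ orbits on $\Omega$, which $\Gamma_1$ permutes. The stabilizer $(\Delta\cap\Gamma_1)M_1$ of one of them is then a solution of index at most $D^2$.

We show how to find a solution, or to halve $|W|$, at the cost of a factor $2^{O(\lambda^2)}$ in the index. This proves the lemma. Make $W$ a single orbit and descend to the subgroup from Lemma~\ref{lem:johnson}, which we again call $\Gamma$. In outcome~(a), splitting halves $|W|$. Assume outcome~(b).

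Fix $S\subseteq B$ with $|S|=\lambda+9$. Put $\Gamma'=\Gamma_S$, $\Delta'=\Delta\cap\Gamma'$ and $M'=M\cap\Gamma'$. For $v\in W$ put $K_v=\Gamma_{(S)}\cap\Gamma_v$. The groups $\Gamma'$ and $K_v$ have index $2^{O(\lambda^2)}$. So we may assume that $M'$ and all $K_v$ are transitive on $\Omega$, as otherwise we have a solution. Let $W_1$ and $W_2$ be the sets of affected and unaffected points for the action of $\Gamma'$ on $S$.

Suppose that $M'_{(W_1)}$ is intransitive on $\Omega$. We descend to $\Gamma'$, split to obtain the set $W_1$, and descend to $\Gamma_{(S)}$. By Theorem~\ref{thm:babai}, all orbits on $W_1$ now have length at most $|W|/|S|$. Splitting then halves $|W|$.

Suppose instead that $M'_{(W_1)}$ is transitive on $\Omega$. From $\Gamma=\Delta K_v$ we get $\Gamma'=\Delta'K_v$ and $\Gamma'_v=\Delta'_vK_v$. Since $K_v$ is trivial on $S$, the group $\Delta'$ is a giant on $S$ with the same affected points as $\Gamma'$. By Theorem~\ref{thm:babai}, $L=\Delta'_{(W_2)}$ is a giant on $S$. A commutator of an element of $L$ with an element of $M'_{(W_1)}$ lies in $M$ and fixes both $W_1$ and $W_2$ pointwise. It therefore acts trivially on $\Omega$. So on $\Omega$ the group $L$ fixes a point and commutes with a transitive group, which forces it to act trivially.

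Let $Y$ be the kernel of $\Gamma$ on $\Omega$. It can be computed by repeatedly intersecting with conjugates under the generators of $\Gamma$, starting from $\Delta$. It is normal and contains $L$, so it induces $\Alt(B)$. Hence $\Gamma=\Gamma_0Y$ for $\Gamma_0=\Gamma_{(B)}$. The normal subgroup $M$ either lies in $\Gamma_0$ or induces $\Alt(B)$. In the latter case so does $[M,Y]\le M\cap Y$, and thus $M=(M\cap\Gamma_0)(M\cap Y)$. Either way $M\cap\Gamma_0$ is transitive on $\Omega$, and we descend to $\Gamma_0$.

This last descent costs nothing. A solution $K\le\Gamma_0$ yields the solution $KY$, and $[\Gamma:KY]\le[\Gamma_0:K]$. The orbits of $\Gamma_0$ lie within fibers of $\sigma$, so splitting halves $|W|$.
\end{proof}

\begin{theorem}\label{thm:ladder}
Given $\Delta\le\Gamma\le\Sym(n)$, a $2^{\polylog n}$-ladder from $\Gamma$ to $\Delta$ can be computed in time $2^{\polylog n}$.
\end{theorem}
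\begin{proof}
If $\Delta\ne\Gamma$, take $K$ from Lemma~\ref{lem:detect}. Let $W$ be the set of cosets $K\gamma$, and let $E$ be the $\Delta$-orbit of the coset $K$. As $K\Delta\ne\Gamma$, this is a nonempty proper subset of $W$, so $\Delta\le\Gamma_E<\Gamma$. Lemma~\ref{lem:setstab} with $N=2^{O(\log^3n)}$ gives a ladder from $\Gamma$ to $\Gamma_E$. Repeat with $\Gamma_E$ in place of $\Gamma$. We reach $\Delta$ after at most $\log n!$ steps, and concatenate the ladders.
\end{proof}

\section{Canonizing sets of labeling cosets}

The ladder depends only on the two groups, so it can be used in an invariant algorithm. We walk along it until the input becomes unbalanced, and then carry this information back to the top.

\begin{theorem}\label{thm:cosets}
A canonical labeling of a set $J$ of $m$ labeling cosets on an $n$-set $V$ can be computed in time $2^{\polylog n}m^{O(1)}$.
\end{theorem}
\begin{proof}
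We maintain a labeling coset $\Lambda=\rho\Gamma$ that is invariantly computed from $J$, starting with the set of all labelings. Invariance implies $\Aut(J)\le\Aut(\Lambda)$. If $\Aut(\Lambda)$ preserves $J$, then $\Lambda$ is a canonical labeling. Otherwise we replace $\Lambda$ by a proper subcoset. There are at most $\log n!$ such rounds, and we describe one.

Canonize each member of $J$ within $\Lambda$ by Theorem~\ref{thm:small}. For a canonical form $F$ that occurs, the cosets $\tau F$ with $\tau\in\Lambda$ form one orbit of $\Aut(\Lambda)$. This orbit has length $[\Gamma:\Delta]$, where $\Delta=\{\gamma\in\Gamma\mid\gamma F=F\}$. The members of $J$ in the orbit are those with form $F$, and their canonical labelings are cosets $\tau\Delta$. If $J$ contains all these orbits entirely, we stop. Otherwise take the least $F$ for which it does not, and put $U=\{\tau\in\Lambda\mid\tau F\in J\}$.

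Let $\mu$ be the distribution of $\tau^{-1}\rho$ for a uniformly random $\tau\in U$. Then $\|\mu\|_\Delta\le m$ and $\|\mu\|_\Delta<[\Gamma:\Delta]$. So $\mu$ is not balanced for $\Delta$. Compute a $c$-ladder $K_0,\dots,K_\ell$ from $\Gamma$ to $\Delta$ by Theorem~\ref{thm:ladder}.

The \emph{nodes of level $j$} are the cosets $\Xi=\tau K_j$ with $\tau\in\Lambda$. The \emph{profile} of such a node is the distribution of $\tau^{-1}\Xi$ on the cosets $\gamma K_j$ in $\Gamma$, for a uniformly random $\tau\in U$. For $\Xi=\rho\gamma'^{-1}K_j$, the profile takes the value $\mu(\gamma K_j\gamma')$ at $\gamma K_j$. For fixed $\gamma K_j$ these values sum to $1$ over all nodes. Hence $\mu$ is balanced for $K_j$ if and only if all nodes of level $j$ have the same profile. Let $i$ be the first level on which the profiles differ.

For $j=i,i-1,\dots,0$ we assign to each node $\Xi$ of level $j$ an integer \emph{type} and a labeling coset $\Theta(\Xi)\subseteq\Xi$. On level $i$, the type is the rank of the profile among all profiles of that level, and $\Theta(\Xi)=\Xi$. For $j<i$, the \emph{successors} of $\Xi$ are the nodes of level $j+1$ that intersect it. Let $O(\Xi)$ be the pair consisting of $\Xi$ and the set of cosets $\Theta(\Xi')$ of its successors $\Xi'$, colored by their types. We canonize this set within $\Xi$ by Theorem~\ref{thm:small} and call the result $\Theta(\Xi)$. The type of $\Xi$ is the rank of the canonical form of $O(\Xi)$ among those of its level. The round returns $\Theta(\Lambda)$.

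\emph{Correctness.} All steps are invariant, since the profiles do not depend on the choice of $\rho$. We must show that $\Theta(\Lambda)\ne\Lambda$. Let $a\in\Aut(\Lambda)$, and let $\Xi$ and $\Xi_1$ be nodes of the same level and type with $a\Theta(\Xi)=\Theta(\Xi_1)$. We claim that for every descendant $\Xi'$ of $\Xi$ on level $i$, the nodes $\Xi'$ and $a\Xi'$ have the same profile.

On level $i$ this holds by definition. On an earlier level, equality of the canonical forms gives $aO(\Xi)=O(\Xi_1)$. So for each successor $\Xi'$ of $\Xi$ there is a successor $\Xi_1'$ of $\Xi_1$ of the same type with $a\Theta(\Xi')=\Theta(\Xi'_1)$. The claim follows by induction.

Every node of level $i$ is a descendant of $\Lambda$. Thus $\Aut(\Theta(\Lambda))$ preserves the profiles on level $i$. The group $\Aut(\Lambda)$ does not, because it is transitive on that level.

\emph{Running time.} By (L2), each level $j<i$ has at most $cm^\alpha$ nodes. By (L1), each node has at most $c$ successors, so level $i$ has at most $c^2m^\alpha$ nodes. Later levels are never constructed. Profiles can be computed in time polynomial in these numbers and $n$. Indeed, $U$ is a union of at most $m$ cosets $\tau\Delta$, and over each of them $\tau^{-1}\Xi$ is uniformly distributed on one orbit of $\Delta$. Finally, each use of Theorem~\ref{thm:small} involves at most $c+1$ cosets. As $c$ and $\ell$ are $2^{\polylog n}$, the bound follows.
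\end{proof}

By the remarks after Theorem~\ref{thm:small}, the same bound holds for colored sets and for canonization within a given coset.

\section{Invariant tree decompositions of polynomial width}

In this section an \emph{$L$-$R$-separator} is a set that meets every path from $L$ to $R$. It may intersect $L$ and $R$. Among the minimum separators there is a unique one closest to $L$, and a flow computation finds it. The same is true for separators of two non-adjacent vertices that avoid these vertices. The following lemma is from~\cite{LPPS}. We include a short proof.

\begin{lemma}\label{lem:uncross}
Let $S$ be a set of vertices of a graph $H$. For $i\in[t]$ let $T_i$ be a minimum $L_i$-$R_i$-separator, where $L_i,R_i\subseteq S$. Then every component $Z$ of $H-(S\cup T_1\cup\dots\cup T_t)$ satisfies $|N(Z)|\le|S|$.
\end{lemma}
\begin{proof}
The case $t=0$ is clear. Let $Z'\supseteq Z$ be the component obtained when $T_t$ is omitted. By symmetry, assume that $H-T_t$ has no path from $Z$ to $R_t$. Take $|T_t|$ disjoint paths from $L_t$ to $R_t$. Each contains exactly one vertex of $T_t$. From each vertex of $T_t\cap Z'$, follow its path towards $R_t$ until it first leaves $Z'$. The vertices reached are distinct and lie in $N(Z')\setminus N(Z)$. Since $N(Z)\subseteq N(Z')\cup(T_t\cap Z')$, we get $|N(Z)|\le|N(Z')|$, and induction applies.
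\end{proof}

The exponential bags in~\cite{LPPS,GNSW} arise from using all small pairs $(L,R)$. We select only $|S|$ pairs, using the unique optimum of a convex program. Put $\kappa=k+1$ and $s_0=224\kappa^2$.

\begin{lemma}\label{lem:extend}
Let $C$ be a connected set of vertices in a graph $H$, and let $S=N(C)$ satisfy $|S|>s_0$. A polynomial-time invariant algorithm either correctly reports $\tw(H)>k$, or finds a nonempty set $X\subseteq C$ with $|X|\le8\kappa|S|$ such that every component $Z$ of $H[C\setminus X]$ satisfies $|N(Z)|\le|S|$.
\end{lemma}
\begin{proof}
Let $H'=H[C\cup S]$. For weights $x\colon V(H')\to[0,1]$, let $d(u,v)$ be the least weight of a path from $u$ to $v$ in $H'$, with both ends counted. Call $x$ \emph{spreading} if
\[\sum_vx_v\le\kappa\qquad\text{and}\qquad\sum_{v\in S}\min\{1,d(u,v)\}\ge|S|/2\quad\text{for all }u\in S.\]
If $\tw(H)\le k$, then $H'$ has a bag of at most $\kappa$ vertices whose removal leaves at most $|S|/2$ vertices of $S$ in each component. The indicator of this bag is spreading. So we may report $\tw(H)>k$ if no spreading weights exist.

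The second condition can be expressed linearly with variables $y_{uv}\in[0,1]$. The constraints are $y_{uu}\le x_u$, $y_{uv}\le y_{uv'}+x_v$ for all edges $vv'$, and $\sum_{v\in S}y_{uv}\ge|S|/2$. Hence there is a unique spreading $x$ that minimizes $\sum_vx_v^2$, and it can be computed exactly in polynomial time~\cite{KTK}. Uniqueness makes it invariant. Let $Y=\{v\mid x_v\ge1/24\}$, so that $|Y|\le24\kappa$.

Suppose first that each component of $H'-Y$ contains fewer than $|S|-|Y|$ vertices of $S$. Take $X=Y\cap C$. If $X$ were empty, $H'-Y$ would be connected and contain $|S|-|Y|$ vertices of $S$. So $X$ is nonempty. The neighbors of a component $Z$ lie in $Y$ or among the vertices of $S$ in one component of $H'-Y$. There are fewer than $|S|$ of them.

Now suppose that some component $H''$ of $H'-Y$ contains at least $|S|-|Y|$ vertices of $S$. For $u\in S$ put
\[L_u=\{v\in S\mid d(u,v)\le1/8\},\qquad R_u=\{v\in S\mid d(u,v)\ge1/4\}.\]
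Let $T_u$ be the minimum $L_u$-$R_u$-separator in $H'$ closest to $L_u$. Every path from $L_u$ to $R_u$ has weight at least $1/8$, so $|T_u|\le8\kappa$ by Menger's theorem. Take $X=C\cap\bigcup_{u\in S}T_u$. By Lemma~\ref{lem:uncross}, it only remains to show that $X$ is nonempty.

The spreading condition gives $|R_u|+(|S|-|R_u|)/4\ge|S|/2$. Hence $|R_u|\ge|S|/3>8\kappa$ for all $u$. Take a rooted spanning tree of $H''$. Repeatedly cut off a lowest vertex, together with its remaining descendants, for which this set has weight at least $1/24$. Including the remainder, we obtain at most $24\kappa+1$ pieces. A path inside a piece uses at most its top vertex and two subtrees below it, each of weight less than $1/24$. So any two vertices of a piece have distance less than $1/8$. Some piece contains at least
\[\frac{|S|-24\kappa}{24\kappa+1}>8\kappa\]
vertices of $S$. For such a vertex $u$, both $L_u$ and $R_u$ contain a vertex outside $T_u$. These two vertices are joined by a path through $C$, so $T_u$ meets $C$.
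\end{proof}

\begin{theorem}\label{thm:decomp}
Let $H$ be a connected graph without clique separators in which non-adjacent vertices are joined by at most $k$ internally disjoint paths. Let $D_0$ be a set of at most $k+3$ vertices that is not a clique. A polynomial-time algorithm, invariant with respect to $(H,D_0,k)$, either correctly reports $\tw(H)>k$ or computes a tree decomposition of width $O(k^6)$ with root bag $D_0$ and at most $n+1$ nodes.
\end{theorem}
\begin{proof}
Let $p=s_0+ks_0^2=O(k^5)$. We process connected sets $C$ with $|N(C)|\le p$, starting with the components of $H-D_0$ as children of the root. For each $C$ we choose a nonempty set $X\subseteq C$ and create the bag $N(C)\cup X$. Its children are obtained from the components of $H[C\setminus X]$. This yields a tree decomposition. It has at most $n+1$ nodes, since the sets $X$ are disjoint.

Let $S=N(C)$. If $|S|>s_0$, take $X$ from Lemma~\ref{lem:extend}. Otherwise, note that $S$ is not a clique. If it were, some vertex of $D_0$ would lie outside $C\cup S$, and $S$ would be a clique separator. For each ordered pair $(u,v)$ of non-adjacent vertices of $S$, take the minimum subset of $C$ that separates $u$ from $v$ in $H[C\cup\{u,v\}]$ and is closest to $u$. It has between $1$ and $k$ vertices. Let $X$ be the union of these sets, so that $|S\cup X|\le p$.

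In both cases the new components have at most $p$ neighbors, and the bag has at most $(8\kappa+1)p$ vertices.
\end{proof}

\section{Applications to fpt isomorphism results}

We now run dynamic programming over an invariant family of decompositions, as proposed in~\cite{OS}, and process each bag with Theorem~\ref{thm:cosets}.

\begin{theorem}\label{thm:main}
There is a canonical form for graphs that can be computed deterministically in time $2^{\polylog k}n^{O(1)}$, where $n$ is the number of vertices and $k$ is the tree width. In particular, isomorphism can be decided within this bound.
\end{theorem}
\begin{proof}
Components can be canonized separately and sorted, so let $G$ be connected. We describe an invariant algorithm that, given $k$, either computes a copy of $G$ on $[n]$ or correctly reports $\tw(G)>k$. We run it for $k=1,2,\dots$ until it succeeds.

As long as there are non-adjacent pairs joined by more than $k$ internally disjoint paths, make all such pairs adjacent. Call the resulting graph $H$. Every such pair shares a bag in each tree decomposition of width at most $k$~\cite{Bod03}. So $\tw(G)\le k$ implies $\tw(H)\le k$. Apply Theorem~\ref{thm:atoms} to $H$. For a node $t$, let $A_t$ be its bag and let $S_t$ be its adhesion set with its parent, which is empty at the root. Report $\tw(G)>k$ if some $S_t$, or some $A_t$ that is a clique, has more than $k+1$ vertices.

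We give each $t$ a nonempty set of \emph{options}, which are tree decompositions of $H[A_t]$. If $A_t$ is a clique, the only option consists of the single bag $A_t$. Otherwise, each non-adjacent pair $u,v\in A_t$ gives one option, obtained from Theorem~\ref{thm:decomp} with root bag $S_t\cup\{u,v\}$. If any of these calls reports large tree width, so do we. In every option we attach each child $t'$ of $t$ below the topmost bag that contains the clique $S_{t'}$.

This gives an invariant directed acyclic graph of polynomial size. It has \emph{choice nodes} $t$, whose children are the roots of their options, and \emph{bag nodes}. Selecting one option at every choice node yields a tree decomposition of $G$ of width $O(k^6)$. For a node $z$, let $G_z$ be the subgraph of $G$ induced by all bags at or below $z$. For a bag node $z$, let $S_z$ be its adhesion set with the bag above it. For the root of an option of $t$, this set is $S_t$, and $G_z=G_t$.

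Working upwards, we invariantly compute for each node $z$ a graph $F_z$ on $[|V(G_z)|]$ and a labeling coset $\Lambda_z$ of $S_z$ such that
\begin{equation}\label{eq:sound}
\text{every member of $\Lambda_z$ extends to an isomorphism from $G_z$ to $F_z$.}
\end{equation}

At a choice node $t$, let $F_t$ be the least graph $F_z$ among its children $z$. Let $\Lambda_t$ be the smallest labeling coset containing $\Lambda_z$ for all children with $F_z=F_t$. The labelings of $S_t$ that extend to isomorphisms onto $F_t$ form a labeling coset, so~\eqref{eq:sound} holds.

At a bag node $z$ with bag $D$, we form a set of colored labeling cosets on $D$. Each edge of $G[D]$ contributes the labelings that map it to $\{1,2\}$, with a color reserved for edges. Each child $y$ contributes the coset $\widehat\Lambda_y$ of labelings of $D$ whose restriction to $S_y$ lies in $\Lambda_y$. Its color records $F_y$, $|S_y|$, and the number of children that have the same triple $(F_y,|S_y|,\widehat\Lambda_y)$. By Theorem~\ref{thm:cosets}, we canonize this set within the coset of labelings that map $S_z$ onto $[|S_z|]$. Let $\Theta$ be the result, and let $\Lambda_z$ be its restriction to $S_z$.

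To define $F_z$, take $\rho\in\Theta$ and start with the image of $G[D]$ under $\rho$. Sort the children $y$ by color and then by the coset $\rho^{-1}\widehat\Lambda_y$. For each child in turn, let $\pi$ be the least element of this coset, and add a new copy of $F_y$. Identify its vertex $i$ with the vertex $i^{\pi^{-1}}$ for all $i\le|S_y|$, and give its other vertices the next unused numbers in order.

\emph{Correctness.} The graph $F_z$ depends only on the canonical form of the colored set. It is therefore invariant and independent of $\rho$. Since $\rho\pi\in\widehat\Lambda_y$, the restriction of $\rho\pi$ to $S_y$ extends to an isomorphism from $G_y$ to $F_y$. After the identification, this isomorphism agrees with $\rho$ on $S_y$. The graph $G_z$ is the union of $G[D]$ and the graphs $G_y$, and the sets $V(G_y)\setminus S_y$ are disjoint from $D$ and from each other. So $\rho$ extends to an isomorphism from $G_z$ to $F_z$, which proves~\eqref{eq:sound}. At the root we obtain an invariant copy of $G$.

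\emph{Running time.} There are $n^{O(1)}$ nodes. Each bag node involves $n^{O(1)}$ cosets on $O(k^6)$ points and takes time $2^{\polylog k}n^{O(1)}$. All other steps take polynomial time.
\end{proof}

A graph of strong tree width $k$ has tree width less than $2k$. The theorem therefore also applies to strong tree width and to its connected and distance variants studied in~\cite{OS}. Theorem~\ref{thm:cosets} has further consequences that do not involve decompositions.

\begin{corollary}
The following can be done in time $2^{\polylog n}m^{O(1)}$.
\begin{enumerate}
\item Canonizing a hypergraph with $n$ vertices and $m$ edges.
\item Canonizing a code with $m$ words of length $n$ under coordinate permutations.
\item Deciding whether two subgroups of $\Sym(n)$ of order $m$ are conjugate.
\end{enumerate}
\end{corollary}
\begin{proof}
Represent a word by the coset of labelings that sort its letters, colored by the sorted word. This gives Part~2, and Part~1 is the binary case. For Part~3, list each group. Represent a permutation by the labelings that turn it into a fixed permutation of the same cycle type, colored by that type. In each case the isomorphisms of the colored sets are exactly those of the inputs, and Theorem~\ref{thm:cosets} applies.
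\end{proof}

\section{Conclusion}

We have shown that the dependence of isomorphism testing and canonization on tree width is at most quasipolynomial, with a polynomial in $n$ of fixed degree. Any bound below quasipolynomial in $k$ would give the same improvement for all graphs.

We have not optimized either exponent, and both are large. In particular, our bound does not recover the running time $n^{O(\log n)}$ of~\cite{HJ} when $k$ is close to $n$. It remains open whether $k^{O(\log k)}n^{O(1)}$ is possible, and whether the dependence on $n$ can be made nearly linear. Our method also leaves open whether isomorphism is fixed-parameter tractable in the maximum degree, since it applies the group-theoretic machinery only to small bags.

\end{document}
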